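# Sharp decoupling for fractal subsets of the paraboloid and the moment curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\ell^2$ decoupling when only the caps above a fractal set are active. For sets of Assouad dimension $\alpha$, we prove decoupling up to $p=2+4/\alpha$ on the paraboloid and up to $p=2+(k^2+k-2)/\alpha$ on the moment curve of degree $k$. Both exponents are optimal. We also obtain the sharp weighted Vinogradov mean value theorem for integers with restricted digits. The tools are a classification of caps, a high–low decomposition, and a count of solutions in many variables.

**Contents.** 1. Introduction. 2. Sorting the caps. 3. Points reached from almost every direction. 4. Proof of Conjecture B. 5. Cantor sets and additive energies.

## 1. Introduction

### 1.1. Decoupling with few active caps

Let $\Phi:\mathbb R^d\to\mathbb R^D$ be one of the maps
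$$\text{(P)}\quad \Phi(\xi)=(\xi,|\xi|^2),\ \ d\ge1,\qquad\qquad \text{(M)}\quad \Phi(\xi)=(\xi,\xi^2,\dots,\xi^k),\ \ d=1,\ k\ge2.$$
In case (P) we put $k=2$. In both cases,
$$w=2+3+\dots+k,\qquad \Gamma=\tfrac12k(k-1).$$

For a cube $\theta=a_\theta+[0,\delta]^d$, define the matrix $T_\theta$ by $\Phi(a_\theta+\delta\xi)=\Phi(a_\theta)+T_\theta\Phi(\xi)$. The *cap* above $\theta$ is $\Phi(a_\theta)+T_\theta[-2d,2d]^D$.

Let $\mathcal E$ be a family of dyadic $\delta$-cubes in $[0,1]^d$, and let $2\le p<\infty$. We denote by $\mathrm{Dec}_p(\mathcal E)$ the best constant in
$$\Big\|\sum_{\theta\in\mathcal E}f_\theta\Big\|_p\le \mathrm{Dec}_p(\mathcal E)\Big(\sum_{\theta\in\mathcal E}\|f_\theta\|_p^2\Big)^{1/2},$$
where $f_\theta$ has its spectrum (Fourier support) in the cap above $\theta$. The constant $\mathrm{Flat}_p(\mathcal E)$ is defined in the same way for functions on $\mathbb R^d$ with spectrum in $\theta$ itself. By interpolation,
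$$\mathrm{Flat}_p(\mathcal E)\lesssim(\#\mathcal E)^{\frac12-\frac1p}.\tag{1.1}$$

The growth exponent of $\mathrm{Dec}_p$ is known when all cubes are active. The problem is to find it when $\mathcal E$ covers a fractal.

### 1.2. A conjecture for sets of given dimension

Take dyadic numbers $\delta\le r\le R\le1$ and a dyadic $R$-cube $\sigma$. Let $\mathcal E_r(\sigma)$ be the family of dyadic $r$-cubes in $\sigma$ that contain a member of $\mathcal E$. We formulate the expected answer as follows.

**Conjecture A.** *If $\#\mathcal E_r(\sigma)\le A(R/r)^\alpha$ for all $r,R,\sigma$, then*
$$\mathrm{Dec}_p(\mathcal E)\lesssim_{A,\epsilon}\delta^{-\epsilon}\Big(1+\delta^{-\alpha(\frac12-\frac1p)+\frac wp}\Big).$$
*In particular, decoupling holds with $\epsilon$ loss for $p\le2+2w/\alpha$.*

This covers Ahlfors regular sets and, thanks to the $\epsilon$, all sets of Assouad dimension $\alpha$. A hypothesis on $\#\mathcal E$ alone would not suffice, since a block of consecutive cubes rescales to the full family.

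### 1.3. Known results on Conjecture A

- The case $\alpha=d$ is due to Bourgain–Demeter [BD] for (P) and to Bourgain–Demeter–Guth [BDG] for (M); see also Wooley [W]. On the parabola, interpolation then gives the bound $\delta^{-\epsilon}(\#\mathcal E)^{\frac12-\frac3p}$ for $p\ge6$.
- Biggs [Bi] proved Vinogradov-type estimates for integers with restricted digits, when the digits satisfy few additive relations.
- Chang, de Dios Pont, Greenfeld, Jamneshan, Li and Madrid [C+] bounded the exponent of a Cantor set on the parabola at $3p$ by its flat exponent at $p$. This gains little over interpolation when the digits form a long progression.
- The closest work is that of Demeter and Fu [DF], who improve on the interpolation bound for Ahlfors regular subsets of the parabola. They also discuss the expectation that iterated sumsets with minimal growth in the first coordinate have almost maximal growth in the second.

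To our knowledge, Conjecture A was open for every $0<\alpha<1$, already on the parabola.

### 1.4. A more precise conjecture

Dimension does not see arithmetic structure, but the flat constant does. Functions concentrated near $\mathbb R^d\times\{0\}$ show (Section 5.1) that
$$\mathrm{Dec}_p(\mathcal E)\gtrsim1+\delta^{w/p}\,\mathrm{Flat}_p(\mathcal E).\tag{1.2}$$
The next statement says that there is no other obstruction. Fix $p$, $A\ge1$ and $\kappa\ge0$. Call $\mathcal E$ *admissible* if $\mathrm{Flat}_p(\mathcal E_r(\sigma))\le A(R/r)^\kappa$ for all $r,R,\sigma$.

**Conjecture B.** *Admissible families satisfy*
$$\mathrm{Dec}_p(\mathcal E)\lesssim_{A,\epsilon}\delta^{-\epsilon}\big(1+\delta^{-\kappa+w/p}\big).$$

### 1.5. Main results

**Theorem 1.1.** *Conjecture B holds for (P) in every dimension and for (M) in every degree.*

**Theorem 1.2.** *Conjecture A holds in the same generality. Its exponent is optimal for every $p$ and every $0<\alpha\le d$.*

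For a base $b\ge2$ and a nonempty digit set $\mathcal D\subset\{0,\dots,b-1\}^d$, let
$$\mathcal C=\Big\{\sum_{j\ge1}a_jb^{-j}:a_j\in\mathcal D\Big\},\qquad \mathcal N_n=\Big\{\sum_{0\le j<n}a_jb^j:a_j\in\mathcal D\Big\}.$$
Let $\mathcal C_\delta$ be the family of dyadic $\delta$-cubes in $[0,1]^d$ meeting $\mathcal C$. For a finite set $\mathcal N$ of lattice points, let $\Lambda_p(\mathcal N)$ be the largest ratio $\|f\|_p/\|f\|_2$ among trigonometric polynomials with spectrum in $\mathcal N$.

**Theorem 1.3.** *The limit $\kappa_p=\lim_n \frac1n\log_b\Lambda_p(\mathcal N_n)$ exists. With $\eta_p=\max(0,\kappa_p-w/p)$,*
$$\mathrm{Dec}_p(\mathcal C_\delta)=\delta^{-\eta_p+o(1)},\qquad \Lambda_p(\Phi(\mathcal N_n))=b^{n(\eta_p+o(1))}.$$

For instance, the middle-thirds Cantor set on the parabola decouples with $\epsilon$ loss for $p\le9.50$, and does not for $p\ge9.51$.

The proofs do not use [BD] or [BDG], which they recover as special cases. We do not remove the factor $\delta^{-\epsilon}$, and we do not quantify the dependence on $A$.

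### 1.6. Outline of the argument

*1.6.1. Sorting caps.* Our first step resembles the treatment of lattice points near a circle by Demeter and Germain [DG]. They sort caps by the number and the alignment of the points they contain, decouple down to flat caps, and pay the flat cost (1.1) inside each one.

In Section 2 we sort at every scale, using the broad–narrow distinction of [BG] and the regularization of trees found in [KS]. Our curved-then-flat estimate is Lemma 2.3. It loses a power of the scale, but we will need it only on a set small enough to repay the loss.

*1.6.2. A small exceptional set.* Section 3 bounds the set of points covered by sparse wave packets from almost all active directions. It combines the high–low method [GSW, GMW] with the classical Vinogradov iteration (see [CH+]). It also uses an elementary form of the principle that non-concentrated measures flatten under convolution (see [RS]).

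*1.6.3. Closing the argument.* Outside this set, refined decoupling in the sense of [GIOW] gains a power. Section 4 deduces that any exponent above the conjectured one can be improved.

## 2. Sorting the caps

### 2.1. Rescaling and the induction hypothesis

The case $p=2$ follows from orthogonality, so let $p>2$. Let $\eta$ be the infimum of the exponents $s$ such that $\mathrm{Dec}_p(\mathcal E)\lesssim\delta^{-s}$ for all admissible families.

We argue by induction on $d$ in case (P) and on $k$ in case (M). The parabola requires no induction hypothesis. **Until the end of Section 4 we assume, for a contradiction, that**
$$\eta>\eta_*:=\max(0,\kappa-w/p).$$

A prime on a vector denotes its first $d$ coordinates, a double prime the others, and $e(t)=e^{2\pi it}$. For a $\delta$-cube $\theta\subset[0,1]^d$, Taylor's formula gives
$$(T_\theta z)'=\delta z',\quad T_\theta z=\delta\,D\Phi(a_\theta)z'+O(\delta^2|z|),\quad \|T_\theta^{-1}\|\lesssim\delta^{-k},\quad \det T_\theta=\delta^{d+w}.\tag{2.1}$$

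If $\theta\subset\sigma$, the map $\zeta\mapsto T_\sigma^{-1}(\zeta-\Phi(a_\sigma))$ sends the cap above $\theta$ to the cap above the rescaled cube. Admissibility is preserved by such rescalings, by passing to subfamilies, and by passing to ancestors.

Say that a function is *adapted to $\theta$* if its spectrum lies in $\Phi(a_\theta)+T_\theta[-C,C]^D$ with $C=O(1)$. It is then adapted to every ancestor of $\theta$. Moreover, its spectrum lies in the cap above an ancestor of comparable size. Consequently, if $f_\theta$ is adapted to $\theta\in\mathcal E_r(\sigma)$, then
$$\Big\|\sum f_\theta\Big\|_p\le C_\epsilon(R/r)^{\eta+\epsilon}\Big(\sum\|f_\theta\|_p^2\Big)^{1/2}.\tag{2.2}$$

We use two more standard facts.

- Flat constants change by $O(1)$ factors if the cubes are dilated by $O(1)$ or repeated $O(1)$ times. Indeed, a smooth partition of unity reduces this to $O(1)$ translates of the original family.
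- By Fubini's theorem, a decoupling inequality for a linear projection of the spectra implies the same inequality for the spectra.

### 2.2. Regular families

Let $q$ be a large power of $2$, and let $\mathcal T$ be a family of dyadic cubes of side $\rho=q^{-n}$. Its *nodes of level $i$* are the dyadic $q^{-i}$-cubes containing a member of $\mathcal T$. A *slab* for such a node is the $q^{-i-1}$-neighborhood of an affine hyperplane (a point, if $d=1$).

A node is *narrow* if some slab meets all its children. It is *broad* if every slab meets at most half of them. We call $\mathcal T$ *regular* if, at each level $i<n$, the nodes have the same number of children and are either all narrow or all broad.

**Lemma 2.1.** *Every $\mathcal T$ can be partitioned into at most $(C\log q)^{2n}$ regular families.*

*Proof.* Treat the levels $n-1,\dots,0$ in turn. If a slab meets at least a quarter of the surviving children of a node, keep only those children. Otherwise keep them all. Then reduce their number to a power of $2$, keeping more than half. The node is now narrow in the first case and broad in the second.

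There are $O(\log q)$ possibilities for the type and the number of children. Keep the nodes of the class that carries the most cubes. After $n$ steps we have a regular family containing a proportion at least $(C\log q)^{-n}$ of $\mathcal T$. Remove it and repeat. Since $\#\mathcal T\le q^{dn}$, the bound follows. ∎

### 2.3. Three $L^p$ estimates

**Lemma 2.2** (Aligned caps). *If all cubes of $\mathcal E_r(\sigma)$ meet the $r$-neighborhood of a hyperplane, then (2.2) holds with $\eta_*$ in place of $\eta$.*

*Proof.* If $d=1$, there are $O(1)$ cubes. Otherwise we are in case (P). Rescale to $R=1$ and rotate, so that the hyperplane is $\{\xi_d=c\}$. Write $\xi=(\bar\xi,\xi_d)$. The map
$$(\xi,s)\mapsto(\bar\xi,\ s-2c\xi_d+c^2)$$
sends the spectrum of $f_\theta$ into the $O(r^2)$-neighborhood of the paraboloid above an $O(r)$-ball around $\bar a_\theta\in\mathbb R^{d-1}$.

Assign to $\theta$ a dyadic $r$-cube containing $\bar a_\theta$. This assignment is $O(1)$-to-one, and the resulting cubes lie in $O(1)$ unit cubes.

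They are admissible with constant $O(A)$. To check this at a scale $r_1\ge r$, multiply the test functions on $\mathbb R^{d-1}$ by a fixed function of $x_d$ with spectrum in $[c,c+r_1]$. The new spectra lie in bounded dilates of the $r_1$-ancestors of the original cubes, each used $O(1)$ times. The induction hypothesis in dimension $d-1$ now applies. ∎

**Lemma 2.3** (Curved, then flat). *There is $\lambda<\eta+\Gamma/p$ with the following property. Let $\mathcal T$ be an admissible family of at most $N$ cubes of side $\rho$. Let $f_\tau$ be adapted to $\tau$, with $|f_\tau|\le1$. Then, for every cube $B\subset\mathbb R^D$ of side $\rho^{-1}$,*
$$\Big\|\sum_{\tau\in\mathcal T}f_\tau\Big\|_{L^p(B)}\lesssim\rho^{-\lambda}N^{1/2}|B|^{1/p}.$$

*Proof.* For $1\le j<k$, let $\Phi_j$ consist of the components of $\Phi$ of degree at most $j$, and let
$$s_j=\kappa+\frac1p-\frac{j(j+1)}{2p}.$$
Decoupling for $\Phi_j$ holds with exponent $\max(0,s_j)$, by admissibility if $j=1$ and by induction otherwise. Projection gives $0<\eta\le\max(0,s_j)$, so this exponent equals $s_j$.

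Multiply the $f_\tau$ by a Schwartz bump at the scale of $B$, of modulus at least $1$ on $B$ and with spectrum in a ball of radius $\rho$. The spectrum of each product lies within $O(\rho)$ of $\Phi(a_\tau)$. By (2.1), its projection is adapted, for $\Phi_j$, to the ancestor of $\tau$ of side $\sim\rho^{1/j}$. This also holds for $\Phi_k=\Phi$.

We may therefore decouple with $\Phi$ down to scale $\rho^{1/k}$, and then with $\Phi_j$ from $\rho^{1/(j+1)}$ to $\rho^{1/j}$, for $j=k-1,\dots,1$. This proves the estimate for every $\lambda$ larger than
$$\frac\eta k+\sum_{j<k}\frac{s_j}{j(j+1)}=\frac\eta k+\Big(1-\frac1k\Big)\Big(\kappa-\frac wp\Big)+\frac\Gamma p.$$
This number is less than $\eta+\Gamma/p$, because $\eta>\kappa-w/p$. ∎

The next lemma is a weighted form of refined decoupling, with the unknown exponent $\eta$.

**Lemma 2.4** (Weighted estimate). *Let $\mathcal T$ be an admissible family of $\rho$-cubes and let $f_\tau$ be adapted to $\tau$. Let $H_\tau>0$ satisfy*
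$$H_\tau(x+y)\lesssim(1+|T_\tau^*y|)^{D+1}H_\tau(x).\tag{2.3}$$
*Then*
$$\int\Big|\sum f_\tau\Big|^p\Big(\sum H_\tau\Big)^{1-\frac p2}\lesssim_\epsilon\rho^{-p\eta-\epsilon}\sum\int|f_\tau|^pH_\tau^{1-\frac p2}.$$

*Proof.* Write $f_\sigma,H_\sigma$ for the sums over $\tau\subset\sigma$, and set $I_\sigma=\int|f_\sigma|^pH_\sigma^{1-p/2}$. We use Hölder's inequality in the form
$$\Big(\sum a_i^2\Big)^{\frac p2}\Big(\sum h_i\Big)^{1-\frac p2}\le\sum a_i^ph_i^{1-\frac p2}.\tag{2.4}$$

Let $K\sim\rho^{-\epsilon}$ be dyadic. Suppose that $\sigma$ has side at least $K^k\rho$, and let $\sigma_i$ be its active subcubes of side $K$ times smaller. We claim that
$$I_\sigma\lesssim_\epsilon K^{p\eta+\epsilon}\sum_iI_{\sigma_i}.\tag{2.5}$$

Rescale $\sigma$ to the unit cube. By (2.1) and (2.3), all the weights then satisfy $H(x+y)\lesssim(1+K^{-k}|y|)^{D+1}H(x)$. Let $\psi$ be a nonzero Schwartz function with compact spectrum, and put $\psi_z(x)=K^{-kD/p}\psi(K^{-k}(x-z))$.

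The function $f_{\sigma_i}\psi_z$ is adapted to $\sigma_i$, so (2.2) and (2.4) give
$$\|f_\sigma\psi_z\|_p^p\,H_\sigma(z)^{1-\frac p2}\lesssim_\epsilon K^{p\eta+\epsilon}\sum_i\|f_{\sigma_i}\psi_z\|_p^p\,H_{\sigma_i}(z)^{1-\frac p2}.$$
Each weight satisfies $\int|\psi_z(x)|^pH(z)^{1-p/2}dz\sim H(x)^{1-p/2}$. Integrating in $z$ therefore proves (2.5).

After $O(1/\epsilon)$ applications of (2.5), each cube contains at most $K^{kd}$ members of $\mathcal T$. The pointwise Cauchy–Schwarz inequality and (2.4) finish the proof at a cost $K^{kdp/2}$, which is absorbed by renaming $\epsilon$. ∎

## 3. Points reached from almost every direction

In this section, $L$ is an integer that is large in terms of $k$, and $q$ is large in terms of $L$ and $d$. Set
$$Q=q^L,\qquad m=q^{2k^2+1},\qquad \ell=2mL.$$

### 3.1. Counting solutions in many variables

**Lemma 3.1.** *Consider a regular family whose first $kL$ levels are broad. Let $\omega_1,\dots,\omega_{2m}$ be independent uniformly chosen nodes of level $kL$. Let $v\in\mathbb R^d$ be a unit vector, and put $t_i=v\cdot a_{\omega_i}$. Then, for $|t|\le\sqrt d$ and $H\ge1$,*
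$$\mathbb P\Big(\Big|\sum_{i=1}^{2m}(-1)^i(t_i-t)^l\Big|\le HQ^{-l}\ \text{ for }1\le l<k\Big)\lesssim_{d,k} H^{k-1}Q^{-\Gamma}.$$

*Proof.* For $y\in\mathbb R^{k-1}$, put $P(\xi)=\sum_l y_l(v\cdot\xi-t)^l$ and $\phi(y)=\mathbb E\,e(P(a_{\omega_1}))$. Majorizing the box by a Fejér kernel bounds the probability by
$$CH^{k-1}Q^{-\Gamma}\int_{|y_l|\le Q^l}|\phi(y)|^{2m}dy.$$
It suffices to prove
$$|\phi(y)|^2\le1-q^{-2k^2}\qquad\text{if }1\le|y|_\infty\le Q^{k-1}.\tag{3.1}$$
Indeed, the integral is then $O(1+Q^\Gamma e^{-q})=O(1)$.

Follow each branch down to the first node $\sigma$ on which the oscillation of $P$ is at most $1/2$. Let $s$ be its side. Since $|\nabla P|\lesssim Q^{k-1}$, we have $s\gtrsim Q^{1-k}/q$. Hence $\sigma$ lies at least $k$ levels above level $kL$.

The oscillation of $P$ on $\sigma$ is $\gtrsim q^{1-k}$. If $\sigma$ is the root, this holds because $|y|_\infty\ge1$. Otherwise it holds because $P$ has degree less than $k$ and oscillates by more than $1/2$ on the parent.

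Fix $c\in\mathbb R$ and factor $P-c$ as a polynomial in $v\cdot\xi$. Suppose that $\xi\in\sigma$ and that $v\cdot\xi$ is at distance at least $sq^{-k}$ from the real part of every root. Comparing the factors one at a time gives
$$|P(\xi)-c|\gtrsim q^{-k(k-1)}\sup_\sigma|P-c|\gtrsim q^{1-k^2}.$$

The excluded points lie in at most $k-1$ neighborhoods of hyperplanes, of radius $sq^{-k}$. By broadness at $k$ successive levels, each has conditional probability at most $2^{-k}$ given $\sigma$.

Thus, for two independent nodes $\omega,\tilde\omega\subset\sigma$ of level $kL$, we have $q^{-k^2}\le|P(a_\omega)-P(a_{\tilde\omega})|\le\frac12$ with probability at least $3/4$. Therefore
$$1-\big|\mathbb E[e(P(a_\omega))\mid\sigma]\big|^2=2\,\mathbb E\sin^2\big(\pi(P(a_\omega)-P(a_{\tilde\omega}))\big)\ge q^{-2k^2}.$$
Averaging over $\sigma$ gives (3.1). ∎

### 3.2. A high moment of the high frequencies

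Let $\rho=q^{-n}$ with $L\mid n$. Call a regular family of $\rho$-cubes *spread* if it has at most $n/L^2$ narrow levels.

**Proposition 3.2.** *Let $\mathcal T$ be a disjoint union of spread families, with at most $N$ cubes in all, and let $2\le S\lesssim_Q\rho^{-1/L}$. Suppose that $u_\tau\in L^1\cap L^\infty$ has spectrum in*
$$T_\tau[-1,1]^D\cap\{|\zeta'|\ge\rho/S\}.$$
*Then, with $C_1$ depending only on $k$,*
$$\Big\|\sum_{\tau\in\mathcal T}u_\tau\Big\|_\ell^\ell\lesssim_{q,L}\rho^{\Gamma-C_1/L}N^\ell\max_\tau\|u_\tau\|_\ell^\ell.$$

*Proof.* **Reductions.** The asserted bound on the norm is linear in $N$. By the triangle inequality, we may assume that $\mathcal T$ is a single spread family.

Next apply a smooth partition of unity in $\zeta'$ with $O_Q(\log S)$ pieces, whose kernels are bounded in $L^1$. This costs $O_{q,L}(\rho^{-1/L})$ in the final estimate. We may then assume that all spectra satisfy
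$$|\zeta'-\nu v|\le Q^{-k}\nu,$$
for one unit vector $v$ and one number $\nu\ge\rho/S$.

For a node $\sigma$, let $u_\sigma$ be the *average* of $u_\tau$ over $\tau\subset\sigma$. For $0\le j\le J=n/L$, let $U_j$ be the maximum of $\|u_\sigma\|_\ell$ over the nodes of side $Q^{-j}$. After normalization, $U_0\le\dots\le U_J=1$, and we may assume $U_0>0$.

Call $j$ *good* if $Q^{-j-k}\ge S\rho$ and all levels in $[jL,(j+k)L)$ are broad. All but $(k+1)J/L+O_{q,L}(1)$ indices are good.

**Location of the spectra.** Let $j$ be good, and let $\sigma$ be a node of side $s=Q^{-j}$. We describe its subcubes in the coordinates that make $\sigma$ the unit cube.

Let $\zeta$ belong to the spectrum of $u_\tau$, where $\tau\subset\sigma$ has corner $\xi$ in these coordinates. Since $\rho^2/(s\nu)\le S\rho/s\le Q^{-k}$, formula (2.1) gives
$$\frac s\nu\,T_\sigma^{-1}\zeta=\partial_v\Phi(\xi)+O(Q^{-k}).\tag{3.2}$$
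In both cases (P) and (M), the components of $\partial_v\Phi(\xi)$ span the polynomials of degree less than $k$ in $v\cdot\xi$.

**One step of the iteration.** By regularity, $u_\sigma$ is the average of the functions attached to its descendants at any given level. By convexity, some descendant $\sigma_1$ of relative side $Q^{-1}$ satisfies
$$\int|u_\sigma|^\ell\le\int|u_\sigma|^{2m}|u_{\sigma_1}|^{\ell-2m}.$$
Expand the first factor as an average over $2m$-tuples $(\omega_i)$ of descendants of relative side $Q^{-k}$. By Hölder's inequality, each resulting integral has modulus at most $U_{j+k}^{2m}U_{j+1}^{\ell-2m}$.

Since $\ell-2m$ is even, such an integral vanishes unless an alternating sum of $\ell$ frequencies is zero. Put $t=v\cdot a_{\sigma_1}$, and note that $v\cdot\xi-t=O(Q^{-1})$ on $\sigma_1$. By (3.2), a nonzero integral requires
$$\Big|\sum_{i=1}^{2m}(-1)^i(v\cdot a_{\omega_i}-t)^l\Big|\lesssim_{d,k}\ell Q^{-l}\qquad(1\le l<k).$$
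By Lemma 3.1, the proportion of such tuples is at most $C\ell^{k-1}Q^{-\Gamma}\le q^{2k^3}Q^{-\Gamma}$. Hence
$$U_j^\ell\le Q^{-\Gamma+2k^3/L}\,U_{j+k}^{2m}\,U_{j+1}^{\ell-2m}.$$

**Summation.** The numbers $y_j=-\ell\log U_j$ decrease to $y_J=0$. Since $2m/\ell=1/L$, every good $j$ satisfies
$$\Big(\Gamma-\frac{2k^3}L\Big)\log Q\le(y_j-y_{j+1})+\frac1L(y_j-y_{j+k}).$$
The right-hand sides add up to at most $(1+k/L)y_0$. As $J\log Q=\log(1/\rho)$, we get
$$y_0\ge\big(\Gamma-O_k(1/L)\big)\log(1/\rho)-O_{q,L}(1),$$
which proves the proposition. ∎

## 4. Proof of Conjecture B

**Choice of parameters.** Let $\lambda$ be given by Lemma 2.3. Fix $L$ so large that Section 3 applies and
$$\lambda-\frac1p\Big(\Gamma-\frac{C_1+1}L\Big)<\eta.\tag{4.1}$$
Put $\epsilon_0=(\eta-\eta_*)/(4L^2)$. Fix $q$ so large that Section 3 applies, that $\ell>1/\eta$, and that
$$C_{\epsilon_0}(C\log q)^2\le q^{\epsilon_0}.\tag{4.2}$$
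The constants in (4.2) come from (2.2) and Lemmas 2.1 and 2.2, and do not depend on $q$.

From now on, implicit constants may depend on $q$ and $L$. The symbol $\lessapprox$ allows a factor $C_\epsilon\delta^{-\epsilon}$ for every $\epsilon>0$.

Let $\mathcal E$ be an admissible family of $\delta$-cubes, with $\delta$ small. Choose $\rho=q^{-n}$ with $L\mid n$ so that $S:=\rho/\delta\sim\rho^{-1/L}$.

**Localization.** Let $f=\sum_{\theta\in\mathcal E}f_\theta$, with $f_\theta$ adapted to $\theta$ and $\sum\|f_\theta\|_p^2=1$. We will show that, for some fixed $c>0$ and every cube $B_0$ of side $\delta^{-k}$,
$$\|f\|_{L^p(B_0)}\lesssim\delta^{-\eta+c}.\tag{4.3}$$
Multiplication by a Schwartz bump for $B_0$ with spectrum in a $\delta^k$-ball preserves adaptedness. Summing over a tiling by such cubes and using Minkowski's inequality then gives $\mathrm{Dec}_p(\mathcal E)\lesssim\delta^{-\eta+c}$. This contradicts the definition of $\eta$.

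**Sampling.** For each $\rho$-cube $\tau$, write
$$f_\tau(x)=\sum_{\theta\subset\tau}f_\theta(x)=e(\Phi(a_\tau)\cdot x)\,g_\tau(T_\tau^*x),\qquad g_\tau=\sum_{\theta\subset\tau}g_\theta.$$
The functions $g_\tau,g_\theta$ have spectra in a fixed bounded set. Hence
$$g_\tau=\sum_{z\in\mathcal L}g_\tau(z)\,\varphi(\cdot-z),$$
where $\mathcal L$ is a fixed small multiple of $\mathbb Z^D$ and $\varphi$ is a fixed Schwartz function with compact spectrum. For every $Z\subset\mathcal L$, the Plancherel–Pólya inequality gives
$$\Big\|\sum_{z\in Z}g_\tau(z)\varphi(\cdot-z)\Big\|_p^p\lesssim\sum_{z\in Z}|g_\tau(z)|^p\lesssim\|g_\tau\|_p^p.\tag{4.4}$$
The part of $f_\tau$ coming from any set of samples is adapted to $\tau$.

Partition $\mathcal L$ into *plates* $\Pi$, on which $z''$ is fixed and $z'$ runs over a cube of $S^d$ points. Let $\mu_\Pi$ be the mean of $|g_\tau|^2$ over $\Pi$. We claim that
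$$\sum_\Pi S^d\mu_\Pi^{p/2}\lesssim\Big(\sum_{\theta\subset\tau}\|g_\theta\|_p^2\Big)^{p/2}.\tag{4.5}$$

Let $\psi_\Pi(y')$ be a Schwartz bump for $\Pi$ with spectrum in a ball of radius $1/S$. In the first $d$ variables, the $g_\theta$ have spectra in boundedly overlapping cubes of side $O(1/S)$. Sampling and orthogonality in $y'$ give
$$\mu_\Pi\lesssim S^{-d}\int\sum_\theta|g_\theta(y',z'')|^2\,|\psi_\Pi(y')|^2\,dy'.$$
Apply Hölder's inequality and sum over the plates. Minkowski's inequality and sampling in $y''$ then give (4.5).

Call a sample $z\in\Pi$ a *peak* if $|g_\tau(z)|^2>S^\eta\mu_\Pi$.

**Case 1: samples that are not peaks.** By (4.4) and (4.5), their contribution to $f_\tau$ has $L^p$ norm $\lesssim S^{\eta/2}(\sum_{\theta\subset\tau}\|f_\theta\|_p^2)^{1/2}$. By (2.2), their contribution to $f$ has norm
$$\lessapprox\rho^{-\eta}S^{\eta/2}=\delta^{-\eta}S^{-\eta/2}.$$
This is acceptable for (4.3), because $\eta>0$.

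**Sorting the peaks.** For a large constant $C_2$, the peaks of modulus at most $\delta^{C_2}$ contribute $O(1)$ to $\|f\|_{L^p(B_0)}$. By (4.4), the moduli and the number of the remaining peaks are $\delta^{-O(1)}$. At a cost $O(\log^2(1/\delta))$, it therefore suffices to bound
$$F=\sum_{\tau\in\mathcal T}F_\tau.$$
Here $F_\tau$ comes from a nonempty set $Z_\tau$ of peaks of modulus $\sim h$, with $\#Z_\tau\sim V\det T_\tau$. The numbers $h$ and $V$ do not depend on $\tau$.

Let $N=\#\mathcal T$. By (4.4), $\|F_\tau\|_p\lesssim hV^{1/p}\lesssim\|f_\tau\|_p$. Applying (2.2) inside each $\tau$ gives
$$W:=N^{1/2}hV^{1/p}\lessapprox S^\eta.$$
It thus remains to prove, for some fixed $c>0$, that
$$\|F\|_p\lessapprox\rho^{-\eta+c}\,W.\tag{4.6}$$
Split $\mathcal T$ into regular families by Lemma 2.1.

**Case 2: families that are not spread.** Decouple one level at a time, using Lemma 2.2 at the narrow levels and (2.2) at the others. There are more than $n/L^2$ narrow levels. By (4.2), all these families together contribute
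$$\lesssim(C\log q)^{2n}\big(C_{\epsilon_0}q^{\eta+\epsilon_0}\big)^nq^{-4\epsilon_0n}\,W\le\rho^{-\eta+2\epsilon_0}W.$$

**The counting function.** Let $\mathcal T_1$ be the union of all the spread families, and let $F_1=\sum_{\tau\in\mathcal T_1}F_\tau$. These families must be treated together, because the gain in Case 3 is too small to pay for their number.

Choose a function $\beta\sim(1+|y|)^{-D-1}$ with spectrum in $[-1,1]^D$. For example, convolve $(1+|y|)^{-D-1}$ with a nonnegative, nonzero Schwartz function with such a spectrum. Set
$$\chi_\tau(x)=\sum_{z\in Z_\tau}\beta(T_\tau^*x-z),\qquad G=\sum_{\tau\in\mathcal T_1}\chi_\tau.$$
The functions $\chi_\tau$ satisfy (2.3), as well as
$$\chi_\tau\lesssim1,\qquad \int\chi_\tau\sim V,\qquad |F_\tau|\lesssim h\chi_\tau.$$
Put $c_0=1/(L\ell)$ and $\Omega=\{G>\rho^{c_0}N\}$.

**Case 3: spread families, outside $\Omega$.** Lemma 2.4 with $H_\tau=\chi_\tau$ gives
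$$\int_{\Omega^c}|F_1|^p\le(\rho^{c_0}N)^{\frac p2-1}\int|F_1|^pG^{1-\frac p2}\lessapprox(\rho^{c_0}N)^{\frac p2-1}\rho^{-p\eta}Nh^pV.$$
The right-hand side equals $\rho^{c_0(p/2-1)}(\rho^{-\eta}W)^p$, which is acceptable for (4.6).

**Case 4: spread families, inside $\Omega$.** If a plate meets $Z_\tau$, then $\mu_\Pi\lesssim S^{-\eta}h^2$. Every plate therefore contains $O(S^{d-\eta})$ points of $Z_\tau$.

Let $\psi$ be a Schwartz function on $\mathbb R^d$ with $\widehat\psi=1$ on the unit ball. Let $\chi_\tau^{\rm lo}$ be the convolution of $\chi_\tau$ with $\delta^d\psi(\delta\,\cdot)$ in the variable $x'$. Since $T_\tau^*(x',0)=(\rho x',0)$, this is convolution with $S^{-d}\psi(\cdot/S)$ in the variable $y'$, where $y=T_\tau^*x$.

The bound for plates shows that, uniformly in $y'$ and $z''$,
$$\sum_{z':\,(z',z'')\in Z_\tau}S^{-d}\big|\psi\big((y'-z')/S\big)\big|\lesssim S^{-\eta}.$$
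Since also $\sum_{z''}\int\beta(y',y''-z'')\,dy'\lesssim1$, we obtain $|\chi_\tau^{\rm lo}|\lesssim S^{-\eta}$. This is $o(\rho^{c_0})$, because $\ell>1/\eta$.

Tile $\mathbb R^D$ by cubes of side $\rho^{-1}$, and let $\widetilde\Omega$ be the union of those that meet $\Omega$. By (2.3), $G\gtrsim\rho^{c_0}N$ on $\widetilde\Omega$. Thus the functions $u_\tau=\chi_\tau-\chi_\tau^{\rm lo}$ satisfy
$$\Big|\sum_{\tau\in\mathcal T_1}u_\tau\Big|\gtrsim\rho^{c_0}N\quad\text{on }\widetilde\Omega.$$
They also satisfy the hypotheses of Proposition 3.2, with $\|u_\tau\|_\ell^\ell\lesssim V$. Since $c_0\ell=1/L$, Chebyshev's inequality gives
$$|\widetilde\Omega|\lesssim\rho^{\Gamma-(C_1+1)/L}\,V.$$

Finally, apply Lemma 2.3 on each cube of $\widetilde\Omega$ and sum:
$$\|F_1\|_{L^p(\Omega)}\lesssim\rho^{-\lambda}N^{1/2}h\,|\widetilde\Omega|^{1/p}\lesssim\rho^{-\lambda+\frac1p\left(\Gamma-\frac{C_1+1}L\right)}W.$$
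By (4.1), this is acceptable for (4.6).

We have proved (4.3), so the assumption $\eta>\eta_*$ is false. This completes the induction and the proof of Theorem 1.1. ∎

## 5. Cantor sets and additive energies

### 5.1. The lower bound (1.2)

A single cap gives $\mathrm{Dec}_p\ge1$. For the second term, write a function with spectrum in $\theta$ as $g_\theta(x')=e(a_\theta\cdot x')\tilde g_\theta(\delta x')$. Choose a Schwartz function $\psi$ on $\mathbb R^{D-d}$ with spectrum in the unit ball and $\psi(0)=1$. Set
$$f_\theta(x)=e(\Phi(a_\theta)\cdot x)\,\tilde g_\theta(y')\,\psi(y''),\qquad y=T_\theta^*x.$$
Then $f_\theta$ has spectrum in the cap above $\theta$, and
$$f_\theta(\cdot,0)=g_\theta,\qquad \|f_\theta\|_p\sim\delta^{-w/p}\|g_\theta\|_p.$$
Bernstein's inequality in $x''$ gives $\|\sum g_\theta\|_p\lesssim\|\sum f_\theta\|_p$, and (1.2) follows.

### 5.2. Proof of Theorem 1.3

Let $K_n$ be the flat constant of the cubes $\nu+[0,1]^d$, $\nu\in\mathcal N_n$. Then $K_n\sim\Lambda_p(\mathcal N_n)$.

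For the lower bound on $K_n$, multiply a trigonometric polynomial by a fixed bump with small spectrum in $[0,1]^d$. For the upper bound, write the test functions as $e(\nu\cdot x)g_\nu(x)$, replace $x$ by $x+u$, and average over $u\in[0,1]^d$. Taylor expansion in $u$ gives
$$\Big\|\sum_\nu e(\nu\cdot x)g_\nu\Big\|_p\le\Lambda_p(\mathcal N_n)\sum_{\gamma\in\mathbb N^d}\frac1{\gamma!}\Big(\sum_\nu\|\partial^\gamma g_\nu\|_p^2\Big)^{1/2},$$
and Bernstein's inequality sums the series.

Self-similarity gives $K_{n_1+n_2}\le K_{n_1}K_{n_2}$, so $\kappa_p$ exists. By the first fact in Section 2.1, dyadic and $b$-adic cubes of comparable size give comparable flat constants. Hence $\mathrm{Flat}_p(\mathcal C_\delta)=\delta^{-\kappa_p+o(1)}$. For the same reason, $\mathcal C_\delta$ is admissible for each $\kappa>\kappa_p$, uniformly in $\delta$. Theorem 1.1 and (1.2) now give the first formula.

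For the second, let $X=b^n$ and $\delta\sim1/X$. Take a Schwartz function $\psi$ with compact spectrum and $|\psi|\ge1$ on $[0,1]^D$. The functions
$$c_\nu\, e(\Phi(\nu/X)\cdot x)\,\psi(X^{-k}x),\qquad \nu\in\mathcal N_n,$$
are adapted to cubes of $\mathcal C_\delta$, with $O(1)$ functions per cube. Decoupling and periodicity give the upper bound.

Conversely, Bernstein's inequality for trigonometric polynomials in $x''$ gives $\Lambda_p(\Phi(\mathcal N_n))\gtrsim X^{-w/p}\Lambda_p(\mathcal N_n)$. Together with $\Lambda_p\ge1$, this is the lower bound. ∎

### 5.3. Proof of Theorem 1.2

The upper bound follows from Theorem 1.1 and (1.1).

For optimality, take $b$ large, $B=\lfloor b^{\alpha/d}/10\rfloor$ and $\mathcal D=\{0,\dots,B-1\}^d$. The families $\mathcal C_\delta$ satisfy the hypothesis of Conjecture A, uniformly in $\delta$.

Consider the points $x\in[0,1)^d$ whose coordinates all have their first $n$ digits in base $b$ less than $\lfloor b/(10B)\rfloor$. They form a set of measure at least $(20B)^{-dn}$. On this set,
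$$\Big|\sum_{\nu\in\mathcal N_n}e(\nu\cdot x)\Big|\ge(B/2)^{dn}.$$
Hence $\kappa_p\ge\alpha(\frac12-\frac1p)-O(1/\log b)$. Apply Theorem 1.3 and let $b\to\infty$. ∎

### 5.4. Vinogradov systems with restricted digits

Let $d=1$, $X=b^n$ and $Y=\#\mathcal N_n$. Let $J_{s,k}$ count the solutions in $\mathcal N_n$ of
$$x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\qquad(1\le j\le k).$$
For every base and every digit set, Theorem 1.3 and (1.1) give
$$J_{s,k}\lesssim_\epsilon X^\epsilon\big(Y^s+Y^{2s-1}X^{-w}\big).$$
By the Cauchy–Schwarz inequality, the $s$-fold sumset of $\Phi(\mathcal N_n)$ has $\gtrsim_\epsilon X^{-\epsilon}\min(Y^s,YX^w)$ elements. For $k=2$ and $s\ge1+2/\alpha$, where $Y=X^\alpha$, this is $YX^{2-\epsilon}$. It is the growth in the second coordinate mentioned in Section 1.3.

### 5.5. The middle-thirds set

Let $b=3$, $\mathcal D=\{0,2\}$ and $p=2s\ge4$. We claim that
$$2^s\le3^{1+p\kappa_p}\le2^s+2^{1-s}.\tag{5.1}$$
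The lower bound follows by taking equal coefficients and $|x|\ll3^{-n}$.

For the upper bound, write $f(x)=f_0(3x)+e(2x)f_1(3x)$. For $j=0,1,2$ we have
$$|f(x+j/3)|^2=u_j\,\big(|f_0(3x)|^2+|f_1(3x)|^2\big),$$
where $u_j\in[0,2]$, $\sum u_j=3$ and $\sum u_j^2\le9/2$.

Consider the quadratic polynomial that agrees with $u^s$ to first order at $1/2$ and takes the value $2^s$ at $2$. It majorizes $u^s$ on $[0,2]$ and has a nonnegative leading coefficient. Comparing with the triple $(2,\frac12,\frac12)$ gives $\sum u_j^s\le2^s+2^{1-s}$. Minkowski's inequality and induction on $n$ prove (5.1).

By Theorem 1.3, decoupling on the parabola holds with $\epsilon$ loss exactly when $3^{1+p\kappa_p}\le27$. By (5.1), this is true for $4\le p\le9.50$ and false for $p\ge9.51$. The range $p<4$ is covered by Theorem 1.2.
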